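# Universal torsors over function fields of complex curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the universal torsor of a geometrically rational surface over $\mathbb C(t)$ need not be stably rational, or even retract rational.

## Introduction

The rational points of a geometrically rational surface $X$ over a field $k$ lift to its universal torsors, which are expected to be simpler than $X$. Colliot-Thélène and Sansuc asked whether a universal torsor with a $k$-point is $k$-rational, or at least stably so [6, §2.8], [4, Problème 5.2]. The answer is positive for conic bundles with four singular fibers [8]. Tschinkel and Zhang proved it for quartic del Pezzo surfaces [19], which also covers conic bundles with five singular fibers, up to stable equivalence. Very recently, Scavia, Tschinkel and Zhang found counterexamples over every finitely generated extension of $\mathbb Q$, using unramified cohomology, and further ones over fields such as $\mathbb Q(s,t)$ and $\mathbb Q_p(t)$, using $R$-equivalence [16].

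These results leave open the geometric case, where $k$ is the function field of a complex curve. Here the universal torsor is unique and always has a rational point. The case has a well-known interest of its own: a positive answer over $\mathbb C(t)$ would imply the unirationality of all conic bundles over $\mathbb P^2_{\mathbb C}$ and of all del Pezzo fibrations over $\mathbb P^1_{\mathbb C}$.

We show that the answer is negative. Over the function field of any complex curve, and for any $n\ge 6$, we construct conic bundles with $n$ singular fibers whose universal torsors are not retract rational. By the results above, the bound on $n$ is sharp. These torsors fall into uncountably many stable birational classes, although the splitting fields of the singular fibers stay fixed. The universal torsors of very general del Pezzo surfaces of degree two and one over $\mathbb C(t)$, with coefficients of large degree, are not retract rational either. We do not decide the case of cubic surfaces, and we obtain no obstruction to unirationality.

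The proof separates the singular fibers into two clusters. The torsor then degenerates, and its two principal components are joined along a product of two tori. Each component remembers the $R$-equivalence class of only one factor. This produces a loop in a dual complex whose cells are $R$-equivalence classes on the strata, and a retract rational variety admits no such loop. Reading irrationality off the strata of a degeneration is an idea of Nicaise–Shinder [14] and Kontsevich–Tschinkel [12], developed by Nicaise–Ottem [13]. The invariance and functoriality of our complex are modeled on those of the ordinary dual complex [18], [2].

Section 1 recalls the equations of the torsors and treats two auxiliary varieties. Section 2 constructs the invariant. Section 3 contains the main result, Theorem 3.1, and Section 4 deduces the statement for del Pezzo surfaces.

## 1. Generalities on torsors and tori

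All fields have characteristic zero. For a projective variety $V$ and an extension $F$ of the ground field, $R$-equivalence on $V(F)$ is generated by the relations $h(0)\sim h(\infty)$, for $h:\mathbb P^1_F\to V_F$. A smooth projective variety is *universally $R$-trivial* if $V(F)/R$ is a single point for every $F$. We use the following standard facts.

* **(R1)** For smooth projective $V$, the set $V(F)/R$ is a stable birational invariant. A rational map of such varieties induces a map on $R$-equivalence classes, given by evaluation where it is defined [5, Prop. 10].
* **(R2)** For a torsor over $V$ under a torus $S$, the evaluation map $V(F)\to H^1(F,S)$ factors through $V(F)/R$ [5, Prop. 12].
* **(R3)** Smooth projective retract rational varieties, in particular stably rational ones, are universally $R$-trivial [3, §2].
* **(R4)** For a projective scheme over a discrete valuation ring, $R$-equivalent points of the generic fiber have $R$-equivalent reductions (Kollár, Madore; see [10]).

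In view of (R1), we call a variety universally $R$-trivial if its smooth projective models are.

Let $k$ be the function field of a curve over an algebraically closed field. It is a $C_1$ field, so $H^1(k,S)=0$ for every torus $S$, and every element of $k$ is a norm from every quadratic extension. A smooth projective geometrically rational surface over $k$ has a $k$-point. It therefore has exactly one universal torsor, and this torsor has $k$-points. We write $N_a$ for the norm of $k(\sqrt a)/k$.

**Proposition 1.1.** *Let $b_1,\dots,b_n\in k^*$ be distinct, and let $a_1,\dots,a_n\in k^*$ be nonsquares whose product is a square.*

1. *There is a smooth relatively minimal conic bundle $X\to\mathbb P^1_k$ whose singular fibers lie exactly over the $b_i$, with splitting fields $k(\sqrt{a_i})$.*
2. *For any such $X$, the universal torsor is birational to $W\times\mathbb A^2$, where $W$ is given by*
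$$N_{a_i}(z_i)=r-b_is\neq0,\qquad i=1,\dots,n.$$

*Proof.* The field $k(x)$ is $C_2$, so Albert forms over it are isotropic. Hence $\sum_i(a_i,x-b_i)\in\mathrm{Br}\,k(x)$ is the class of a quaternion algebra. Its residue at $b_i$ is $a_i$, and it is unramified elsewhere, including at infinity. Take a relatively minimal model of the associated conic.

The second assertion is the description of Colliot-Thélène and Sansuc [6, §2.6], in the form given in [16, Lemma 2.1]. That lemma concerns the torsor which is trivial at a $k$-point of the fiber at infinity, and such a point exists by Tsen's theorem. ∎

Every torus $T$ has a flasque resolution
$$1\to S\to P\to T\to1,$$
with $P$ quasi-trivial and $S$ flasque, split by the splitting field of $T$. We need two of its properties [7, Thm. 2.2 and Prop. 7.4].

* **(F1)** An $S$-torsor over a dense open subset of a smooth scheme extends to the whole scheme.
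* **(F2)** If $P\to T$ has a rational section, then the character lattice of $S$ is a direct summand of a permutation lattice.

Let $a_1,a_2,a_3\in k^*$ be independent modulo squares, and consider the torus
$$T:\qquad N_{a_1}(z_1)=N_{a_2}(z_2)=N_{a_3}(z_3)\neq 0. \tag{1.1}$$
The irrationality of such tori goes back to Shapiro, Tignol and Wadsworth [17]; see also [9]. We give a direct proof of what we need.

**Proposition 1.2.** *For the torus (1.1), the map $P\to T$ has no rational section.*

*Proof.* Let $G=(\mathbb Z/2)^3$ be the Galois group, and let $\chi_i$ be the character attached to $a_i$. For a $\mathbb Z_2[G]$-lattice $M$, put
$$w_H(M)=\log_2|\hat H^0(H,M)|-\log_2|\hat H^{-1}(H,M)|,\qquad \theta(M)=\operatorname{rk}M+\sum_{H\subsetneq G}w_H(M).$$
For $M=\mathbb Z_2[G/G']$ we have $w_H=[G:HG']\log_2|H\cap G'|$. This gives $\theta=8,14,18,22$ for $|G'|=1,2,4,8$. Thus $\theta$ is even on permutation lattices.

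Suppose there is a rational section, and let $0\to\Lambda_S\to\Lambda_P\to\Lambda\to0$ be the sequence of cocharacter lattices, tensored with $\mathbb Z_2$. Since $G$ is a $2$-group, the lattices $\mathbb Z_2[G/G']$ are indecomposable. By (F2) and Krull–Schmidt, $\Lambda_S$ is a permutation lattice. Permutation lattices have $\hat H^{\pm1}=0$, so
$$0\to\hat H^{-1}(H,\Lambda)\to\hat H^0(H,\Lambda_S)\to\hat H^0(H,\Lambda_P)\to\hat H^0(H,\Lambda)\to0$$
is exact. Hence $\theta(\Lambda)=\theta(\Lambda_P)-\theta(\Lambda_S)$ is even.

Now we compute directly. The lattice $\Lambda$ consists of the triples of pairs $(m_i,m_i')$ for which $d=m_i+m_i'$ is independent of $i$. An element $g$ exchanges $m_i$ and $m_i'$ when $\chi_i(g)=-1$. The map $d$ gives an exact sequence
$$0\to\textstyle\bigoplus_i\mathbb Z_2(\chi_i)\to\Lambda\to\mathbb Z_2\to0 .$$
Let $H$ have order $2^\rho>1$, and let $\nu$ be the number of $\chi_i$ that are nontrivial on $H$. We obtain exact sequences
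$$H\to(\mathbb Z/2)^{\nu}\to\hat H^{-1}(H,\Lambda)\to0,\qquad 0\to(\mathbb Z/2^\rho)^{3-\nu}\to\hat H^0(H,\Lambda)\to\mathbb Z/2^\rho .$$
The first map is given by the $\chi_i$, so it is injective. The image of the last map has index two, since the values of $d$ on $\Lambda^H$ are exactly the even ones. Therefore
$$w_H(\Lambda)=(5-\nu)\rho-1-\nu .$$
For $\rho=1$ this is even. For $\rho=2$ it equals $3$ on the three subgroups $\ker\chi_i$, and $0$ on the other four. As $\Lambda$ has rank four, $\theta(\Lambda)$ is odd, a contradiction. ∎

Over our $C_1$ field, separating the three norms restores rationality.

**Lemma 1.3.** *The fourfold given by $N_{a_i}(z_i)=x-i\neq0$, $i=1,2,3$, is $k$-rational.*

*Proof.* Choose a $k$-point on the conic $a_1u_1^2-2a_2u_2^2+a_3u_3^2=0$ with $u_1u_2u_3\ne0$. Then $a_iu_i^2=\mu i+\mu'$ for some $\mu,\mu'\in k$, and $\mu\neq0$ because $a_1a_2$ is not a square. Multiply $z_i$ by an element of norm $\mu$ and write the product as $y_i+y_i'\sqrt{a_i}$. After eliminating $x$, the equations say that
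$$y_i^2-a_i(y_i'^2-u_i^2)$$
is independent of $i$.

We project from the line $y_1=y_2=y_3$, $y_i'=u_i$. Put $y_i=\tau+\lambda p_i$ and $y_i'=u_i+\lambda q_i$, where $p_1=0$ and $(p_2:p_3:q_1:q_2:q_3)\in\mathbb P^4$. Set $g_i=p_i^2-a_iq_i^2$. For $\lambda\ne0$, the condition is that
$$2\tau p_i+\lambda g_i-2a_iu_iq_i$$
be independent of $i$. These are two linear equations in $\tau$ and $\lambda$. Their determinant $2p_2(g_3-g_1)-2p_3(g_2-g_1)$ is not identically zero, so the projection is birational. ∎

## 2. Generalities on degenerations

Fix a field $k_0$ and an extension $F/k_0$. Let $\Delta$ be a smooth projective curve over $k_0$, with function field $K$ and a point $o\in\Delta(k_0)$.

A *model* of a geometrically integral $K$-variety $V$ is a smooth projective $k_0$-variety $\mathcal Y$ with a morphism to $\Delta$, whose generic fiber is birationally identified with $V$, such that the support $D$ of the fiber over $o$ has simple normal crossings. A *stratum* is an irreducible component of an intersection of one or more components of $D$. Strata are smooth and projective. Each irreducible subset of $D$ lies in a smallest stratum.

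**Definition 2.1.** Let $\Gamma_F(\mathcal Y)$ be the set of pairs $(Z,c)$, where $Z$ is a stratum and $c\in Z(F)/R$. We put $(Z,c)\le(Z',c')$ if $Z\subset Z'$ and $c$ maps to $c'$. We identify this partially ordered set with its order complex.

Let $f:\mathcal Y'\to\mathcal Y$ be a $\Delta$-morphism between models of possibly different varieties. It need not be dominant. It induces an order-preserving map $f_*$, sending $(Z',c')$ to the smallest stratum containing $f(Z')$, together with the image of $c'$. We have $(gf)_*\le g_*f_*$ pointwise, so these two maps are homotopic.

**Proposition 2.2.** *If $f$ is birational, then $f_*$ is a homotopy equivalence.*

*Proof.* Assume first that $f$ is the blow-up of a smooth irreducible center $C$ having normal crossings with $D$. We call such a blow-up admissible. By Quillen's fiber lemma [15, Prop. 1.6], it suffices to show that for every $(Z,c)$ the set
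$$\Phi=\{(Z',c'):\ f(Z')\subset Z,\ \ c'\mapsto c\}$$
is contractible. By (R1), we may identify the $R$-equivalence classes on a blow-up, or on a projective bundle, with those on its base.

If $C\not\subset D$, then $C$ is transverse to $Z$. So $f^{-1}(Z)$ is a stratum and a blow-up of $Z$, and $\Phi$ has a greatest element.

Suppose $C\subset D$. For each component $B$ of $Z\cap C$, the projective bundle $E_B=f^{-1}(B)$ is a stratum. Indeed, it is a component of the intersection of the exceptional divisor with the strict transforms of those components of $D$ which contain $Z$ but not $C$. If $Z\subset C$, then $(E_Z,c)$ is the greatest element of $\Phi$.

Otherwise, $f^{-1}(Z)$ is the union of the strict transform $\tilde Z$ and the pairwise disjoint $E_B$. Each $\tilde Z\cap E_B$ is a stratum and a projective bundle over $B$. Thus $\Phi$ is the union of the cone of elements below $(\tilde Z,c)$ and the cones of elements below $(E_B,b)$, where $b\in B(F)/R$ maps to $c$. The latter cones are pairwise disjoint, and each meets the first in the cone of elements below $(\tilde Z\cap E_B,b)$. Hence $\Phi$ is contractible.

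In general, choose a dense open $U\subset\mathcal Y\setminus D$ over which $f$ is an isomorphism. By Hironaka's theorem, admissible blow-ups of $\mathcal Y$ and $\mathcal Y'$ outside $U$ give two models in which the complement of $U$ is a simple normal crossings divisor. We apply weak factorization [1, Thm. 0.3.1], which holds over any field of characteristic zero. It connects these two models by blow-ups and blow-downs whose centers have normal crossings with the boundary. Moreover, each intermediate variety has a morphism to one of the two ends, and hence to $\mathcal Y$. All steps are admissible. Moving along the chain, we see that each of the morphisms to $\mathcal Y$ induces a homotopy equivalence, and therefore so does $f$. ∎

Any two models are dominated by a third, so
$$\mathcal H_F(V):=H_1(\Gamma_F(\mathcal Y),\mathbb Z)$$
does not depend on the model. Since $\Gamma_F(\mathcal Y\times\mathbb P^1)=\Gamma_F(\mathcal Y)$, it is a stable birational invariant of $V$ over $K$.

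**Proposition 2.3.** *Let $V$ be smooth and projective over $K$. Then $\mathcal H_F(V)=0$ in each of the following cases:*

1. *$V$ is stably birational over $K$ to a variety defined over $k_0$;*
2. *the generic point of $V$ is $R$-equivalent over $K(V)$ to a $K$-point.*

*Proof.* In the first case, use a product model $V_0\times\Delta$. Its complex is discrete.

For the second, take a model $\mathcal Y$ with generic fiber $V$. A point of $V(K(V))$ is a rational map $g:V\dashrightarrow V$. It extends to a morphism from some model to $\mathcal Y$, and so defines an endomorphism $g_*$ of $\mathcal H_F(V)$. This is independent of choices by Proposition 2.2. The generic point induces the identity. A $K$-point induces zero, since the corresponding morphism factors through $\Delta$, whose complex is a point.

It remains to show that $g_{0*}=g_{\infty*}$ when $g_0$ and $g_\infty$ are the values of a morphism $h:\mathbb P^1_{K(V)}\to V$. Choose a model $\mathcal P\to\mathcal Y\times\mathbb P^1$ of $V\times\mathbb P^1$ on which $h$ becomes a morphism to $\mathcal Y$. We can do this without modifying the generic points of $V\times\{0\}$ and $V\times\{\infty\}$, where $h$ is defined. On a suitable model $\mathcal Y'$ of $V$, the two inclusions extend to morphisms $i_0,i_\infty:\mathcal Y'\to\mathcal P$. They have the same composite with the projection $\mathcal P\to\mathcal Y$, and this projection induces an isomorphism on $H_1$. Hence $i_{0*}=i_{\infty*}$ on $H_1$. Composing with $h_*$ gives the claim. ∎

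## 3. Conic bundles with at least six singular fibers

Let $k=\mathbb C(B)$ be the function field of a complex curve, and let $n\ge6$. Choose $a_1,a_2,a_3\in k^*$ independent modulo squares. For $k=\mathbb C(t)$ one can take $a_i=t-i$. Let $C_1\subset\mathbb C$ be a countable algebraically closed field over which $B$ and the $a_i$ are defined, and let $\varepsilon\in\mathbb C$ be transcendental over $C_1$. Put
$$c_i=i\quad(i\le3),\qquad c_i=3+(i-3)\varepsilon,\quad a_i=a_3\quad(3<i\le n-3),$$
$$(a_1',a_2',a_3')=(a_1,\ a_2a_3^{\,n},\ a_3).$$
The product of all the $a_i$ and $a_j'$ is a square. Modulo squares, the $a'_j$ generate the same group as $a_1,a_2,a_3$.

By Proposition 1.1, there is a relatively minimal conic bundle $X_\varepsilon\to\mathbb P^1_k$ with $n$ singular fibers. They lie over the points $c_i$, with splitting fields $k(\sqrt{a_i})$, and over the points $1/(j\varepsilon^2)$, $j=1,2,3$, with splitting fields $k(\sqrt{a_j'})$. Since complex numbers are squares, its universal torsor $\mathcal T_\varepsilon$ is stably birational to
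$$W_\varepsilon:\qquad N_{a_i}(z_i)=r-c_is\ne0,\qquad N_{a_j'}(z_j')=s-j\varepsilon^2r\ne0 .$$

**Theorem 3.1.**

1. *The torsor $\mathcal T_\varepsilon$ has $k$-points but is not universally $R$-trivial. In particular, it is neither stably rational nor retract rational over $k$.*
2. *If $\varepsilon$ and $\varepsilon'$ are algebraically independent over $C_1$, then $\mathcal T_\varepsilon$ and $\mathcal T_{\varepsilon'}$ are not stably birational over $k$.*

Extend $\varepsilon$ to a transcendence basis of $\mathbb C$ over $C_1$, containing $\varepsilon'$ in case (2). Let $C_0\subset\mathbb C$ be the algebraic closure of the field generated by $C_1$ and the basis elements other than $\varepsilon$. Put $k_0=C_0(B)$.

Since $\mathbb C$ is algebraic over $C_0(\varepsilon)$, the field $k$ is the filtered union of the fields $K=C'(B)$, with $C'/C_0(\varepsilon)$ finite. Each such $K$ is the function field of a smooth projective $k_0$-curve $\Delta$, obtained by base change from $C_0$. It has a $k_0$-point $o$ at which $\varepsilon$ vanishes.

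If either assertion of the theorem failed, the relevant chain of rational curves, or the relevant birational map, would be defined over one of the fields $K$. Note that $W_{\varepsilon'}$ is defined over $k_0$. By Proposition 2.3, it is therefore enough to prove the following.

**Proposition 3.2.** *Let $T$ and $T'$ be the $k_0$-tori (1.1) attached to $(a_1,a_2,a_3)$ and $(a_1',a_2',a_3')$, and let $F=k_0(T\times T')$. For every $K$ and $o$ as above, $\mathcal H_F(W_{\varepsilon,K})\neq0$.*

*Proof.* We construct a model, a cycle in its complex, and a map to a graph which detects this cycle.

*Step 1: the model.* Let $\Delta^\circ$ be an affine neighborhood of $o$ on which $\varepsilon$ is regular and has no other zero. Let $m$ be the order of $\varepsilon$ at $o$, and let $\Sigma$ be the minimal resolution of the surface
$$\{uv=\varepsilon\}\subset\mathbb A^2\times\Delta^\circ.$$
Its fiber over $o$ is a chain consisting of the line $v=0$, then $m-1$ copies of $\mathbb P^1_{k_0}$, then the line $u=0$. Define $\mathcal W$ over $\Sigma$ by
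$$N_{a_i}(z_i)=r-c_iu^2s\ne0,\qquad N_{a'_j}(z'_j)=s-jv^2r\neq0,\qquad rs\ne0 .$$
This is a torsor under a torus over an open subset of $\Sigma\times\mathbb G_m^2$, so it is smooth over $k_0$. Taking $u^2s$ and $uz_j'$ as new variables shows that its generic fiber over $\Delta$ is birational to $W_\varepsilon\times\mathbb G_m$.

The fiber of $\mathcal W$ over $o$ is a simple normal crossings chain $A_0,\dots,A_m$, with $v=0$ on $A_0$ and $u=0$ on $A_m$. Each intersection $E_l=A_{l-1}\cap A_l$ is a copy of
$$E:\qquad N_{a_i}(z_i)=r\ne0,\qquad N_{a_j'}(z_j')=s\ne0,$$
and $A_l=E\times\mathbb P^1$ for $0<l<m$. We embed $T\times T'$ in $E$ by setting $z_i=z_3$ for $i>3$.

The functions
$$\xi=u^2s/r,\qquad\eta=v^2r/s$$
are regular on $\mathcal W$ and satisfy
$$\xi\eta=\varepsilon^2,\qquad N_{a_i}(z_i)=r(1-c_i\xi),\qquad N_{a_j'}(z_j')=s(1-j\eta). \tag{3.1}$$
Use a resolution of singularities which preserves the simple normal crossings locus [11, Thm. 10.45]. It gives a model $\mathcal Y$ of $W_\varepsilon\times\mathbb G_m$ which contains $\mathcal W$ as an open subset, and on which $\xi$ and $\eta$ are morphisms to $\mathbb P^1$. The closures $\bar A_l$ and $\bar E_l$ are strata.

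*Step 2: the cycle.* The coordinates $z'_j$ define a morphism $A_0\to T'$. We claim that its generic fiber is rational.

Over $k_0(T')$, the symbols $(a_j',s)$ vanish, and hence so do the symbols $(a_i,s)$. Write $s=N_{a_i}(w_i)$. Dividing $z_i$ by $uw_i$ and putting $x=r/(u^2s)$, we bring the equations of the generic fiber to the form
$$N_{a_i}(z_i)=x-i\quad(i\le3),\qquad N_{a_3}(z_i)=x-3\quad(i>3),$$
with $u$ a free variable. The first three equations define a rational variety, by Lemma 1.3 applied over $k_0$. Each remaining equation says that $z_i/z_3$ has norm one, and so adds a rational curve as a factor. This proves the claim. The same argument shows that $A_m\to T$ has rational generic fiber.

Let $(p,q)\in T(F)\times T'(F)$. By the claim and (R1), the class of $(p,q)\in E_1(F)$ in $\bar A_0(F)/R$ depends only on $q$. Likewise, the class of $(p,q)\in E_m(F)$ in $\bar A_m(F)/R$ depends only on $p$. For $0<l<m$, the copies of $(p,q)$ in $E_l$ and $E_{l+1}$ are joined by a line in $A_l$. So $(p,q)$ defines a path
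$$\gamma(p,q):\qquad \bar A_0>\bar E_1<\bar A_1>\dots>\bar E_m<\bar A_m$$
in $\Gamma_F(\mathcal Y)$. Its initial point depends only on $q$, and its endpoint only on $p$. Consequently
$$\gamma=\gamma(p,q)-\gamma(p,1)+\gamma(1,1)-\gamma(1,q)$$
is a cycle. We take $(p,q)$ to be the generic point of $T\times T'$.

*Step 3: the map to a graph.* Choose flasque resolutions of $T$ and $T'$, with kernels $S$ and $S'$. They give maps
$$\alpha:T(F)\to H^1(F,S),\qquad\beta:T'(F)\to H^1(F,S').$$
We have $\alpha(p)\neq0$. Otherwise, specializing at a general $k_0$-point of the unirational variety $T'$ would give a rational section of $P\to T$, contrary to Proposition 1.2. Similarly $\beta(q)\ne0$.

Let $D$ be the support of the special fiber of $\mathcal Y$, and let $D_\xi,D_\eta\subset D$ be the reduced closed subschemes where $\xi=0$ and $\eta=0$. The equation $\xi\eta=\varepsilon^2$, read in $\mathbb P^1\times\mathbb P^1$, shows that $D=D_\xi\cup D_\eta$.

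Consider the open subset of $\mathcal Y$ where $\xi$ is finite and $1-i\xi\neq0$ for $i=1,2,3$. It contains $\mathcal W$ and $D_\xi$. Let $U$ be its étale cover defined by
$$\rho_i^2=1-i\xi,\qquad i=1,2,3.$$
By (3.1), the triple $(z_i/\rho_i)_{i\le3}$ is a morphism from the preimage of $\mathcal W$ in $U$ to $T$. Pull back the torsor $P\to T$ and extend it to $U$, using (F1). Then restrict it along the section $D_\xi\to U$ given by $\rho_1=\rho_2=\rho_3=1$. We obtain an $S$-torsor on all of $D_\xi$. At an $F$-point of $\mathcal W\cap D_\xi$, its value is $\alpha(z_1,z_2,z_3)$.

By (R2), this torsor assigns an element $\alpha(Z,c)\in H^1(F,S)$ to every $(Z,c)$ with $Z\subset D_\xi$, compatibly with inclusions of strata. In the same way, we define $\beta(Z,c)\in H^1(F,S')$ for $Z\subset D_\eta$.

Let $Q$ be the complete bipartite graph on the sets $H^1(F,S)$ and $H^1(F,S')$. Regard it as a partially ordered set in which each edge lies below its two vertices. Every stratum lies in $D_\xi$ or in $D_\eta$, so we get an order-preserving map
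$$\Gamma_F(\mathcal Y)\to Q,\qquad (Z,c)\mapsto\begin{cases}\text{the vertex }\alpha(Z,c)&\text{if }Z\not\subset D_\eta,\\ \text{the vertex }\beta(Z,c)&\text{if }Z\not\subset D_\xi,\\ \text{the edge }(\alpha(Z,c),\beta(Z,c))&\text{otherwise.}\end{cases}$$
The stratum $\bar A_0$ is not contained in $D_\xi$, and $\bar A_m$ is not contained in $D_\eta$. The other strata on our paths lie in both. Thus each of the four paths maps onto the corresponding edge, and $\gamma$ maps to the square with vertices $\beta(q),\alpha(p),\beta(1),\alpha(1)$. These vertices are distinct, so the square is nonzero in $H_1(Q,\mathbb Z)$. Hence $\gamma$ is nonzero in $H_1(\Gamma_F(\mathcal Y),\mathbb Z)$. ∎

This completes the proof of Theorem 3.1.

## 4. Del Pezzo surfaces of degree two and one

Now let $k=\mathbb C(t)$.

**Lemma 4.1.** *For $n=6$, the surface $X_\varepsilon$ can be chosen to be a del Pezzo surface of degree two.*

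*Proof.* Let $X$ be any choice and let $f$ be the class of a fiber. We have $K_X^2=2$ and $h^0(-K_X)\geq3$. We first study the curves on $X_{\bar k}$.

There is a Galois element $\sigma$ which exchanges the components of exactly two singular fibers. Let $\delta_1,\delta_2$ be the differences of the components of these fibers, so that $\delta_i^2=-4$. For a section $C$, the class $C-\sigma C$ is orthogonal to $f$ and $K_X$. Intersecting with the components of the fibers gives $C-\sigma C=(\pm\delta_1\pm\delta_2)/2$, which has square $-2$. Hence $C^2+1=C\cdot\sigma C\ge0$. By adjunction, $-K_X$ is positive on sections. It is also positive on components of fibers.

Let $C$ be an irreducible curve with $K_X\cdot C\ge0$. A member of $|-K_X|$ through a point of $C$ contains $C$. Thus $C$ is a bisection and $-K_X\sim C+M$, with $M$ effective, vertical and nonzero. Adjunction gives $M\cdot C=2-2p_a(C)\le2$, so
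$$2\le2+K_X\cdot C=-K_X\cdot M=M\cdot C+M^2\le2 .$$
It follows that $K_X\cdot C=0$, $M^2=0$ and $M\sim f$. Hence $X$ is a weak del Pezzo surface, and it is del Pezzo unless $-K_X-f$ is effective.

By Tsen's theorem, $X(k)$ is dense. Choose a $k$-point on a smooth fiber at which the anticanonical map is étale, and let $X'$ be the elementary transform of $X$ at this point. The discussion above applies to $X'$ as well. A member of $|-K_{X'}-f|$ would give a member of $|-K_X|$ singular at the chosen point, and there is none. So $X'$ is del Pezzo. ∎

**Theorem 4.2.** *Let $d$ be sufficiently large. Consider the del Pezzo surfaces*
$$w^2=f_4(x,y,z)\qquad\text{and}\qquad w^2=z^3+f_4(x,y)z+f_6(x,y)$$
*of degree two and one over $\mathbb C(t)$, where the coefficients of the forms $f_i$ are very general polynomials in $t$ of degree at most $d$. Their universal torsors are not universally $R$-trivial, and hence not retract rational.*

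*Proof.* Theorem 3.1 and Lemma 4.1 give one surface of degree two whose torsor is not universally $R$-trivial. Blowing up a general $k$-point gives one of degree one, since this multiplies the torsor birationally by $\mathbb G_m$. In either case, write the equation in the displayed form with polynomial coefficients. Let $d$ be at least their degree, and let $\mathbf f_0$ be the resulting vector of complex coefficients.

Let $C_2$ be the algebraic closure of $\mathbb Q(\mathbf f_0)$. Vectors whose entries are algebraically independent over $C_2$ are all conjugate under $\mathrm{Aut}(\mathbb C)$. It therefore suffices to treat $\mathbf f=\mathbf f_0+\delta\mathbf g$, where $\delta$ and the entries of $\mathbf g$ are algebraically independent over $C_2$.

Choose an algebraically closed field $C_0\supset C_2(\mathbf g)$ such that $\delta$ is a transcendence basis of $\mathbb C/C_0$. Put $k_0=C_0(t)$. Then $\mathbb C(t)$ embeds over $k_0(\delta)$ in
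$$\Omega=\bigcup_e k_0((\delta^{1/e})).$$
The field $\Omega$ has the same absolute Galois group as $k_0$. So it has cohomological dimension one, and universal torsors over it are unique.

The vector $\mathbf f$ defines a smooth family of del Pezzo surfaces over $k_0[[\delta]]$. The universal torsor of the special fiber lifts to this family, because $H^2(\mathcal O)=0$. Its contracted product with a smooth projective equivariant compactification of the Néron–Severi torus is a smooth projective scheme $\mathcal Z$ over $k_0[[\delta]]$. Both fibers of $\mathcal Z$ compactify universal torsors.

Suppose the torsor attached to $\mathbf f$ were universally $R$-trivial over $\mathbb C(t)$. Then so would be $\mathcal Z_\Omega$. For any $F/k_0$, two $F$-points of the special fiber lift to $F[[\delta]]$ by Hensel's lemma. The lifts become $R$-equivalent over some $F((\delta^{1/e}))$, so the two points are $R$-equivalent by (R4). Thus the torsor attached to $\mathbf f_0$ would be universally $R$-trivial over $k_0$, and hence over $\mathbb C(t)$. This is a contradiction. ∎
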